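\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[centering,vscale=0.72,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{ithm}{Theorem}[section]
\newtheorem{iconj}[ithm]{Conjecture}
\newtheorem{icor}[ithm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}
\newtheorem{recollection}[equation]{Recollection}
\newtheorem{construction}[equation]{Construction}
\newtheorem{idefin}[ithm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
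\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\HM}{H_{\mathrm M}}
\newcommand{\HS}{H_{\cS}}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\MAT}{MAT}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cores}{cor}
\newcommand{\Log}{\mathrm{Log}}

\begin{document}

\title[Integral Artin--Tate motives over number fields]{The $K(\pi,1)$ conjecture for integral Artin--Tate motives over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Positselski's $K(\pi,1)$ conjecture for mixed Artin--Tate motives over every number field, for every Galois extension and every ring of coefficients. In particular, integral Tate motives over a number field form the bounded derived category of an exact category.
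\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a field and let $\Lambda$ be a commutative ring. The simplest objects of Voevodsky's category $\DM(K,\Lambda)$ are the Tate motives $\Lambda(n)$, and the groups $\Hom(\Lambda,\Lambda(n)[i])$ are the motivic cohomology groups $H^i(K,\Lambda(n))$. A class of degree one is an extension of $\Lambda$ by $\Lambda(n)$. For instance, an element $a\in K^\times$ defines a \emph{Kummer motive}, whose realizations record the Galois action on the roots of $a$. Beilinson \cite[5.10.D]{Be} predicted that iterated extensions of Tate motives also account for the classes of higher degree, in the sense that motivic cohomology is computed by their Yoneda $\Ext$ groups. With rational coefficients this is the \emph{$K(\pi,1)$ conjecture} of Bloch and Kriz \cite{BK}. Positselski extended the prediction to other coefficients and to the motives $\Lambda[E]$ of finite extensions $E/K$.

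\begin{idefin}
Let $M/K$ be a Galois extension, finite or not. The category $\MAT(M/K,\Lambda)$ of \emph{mixed Artin--Tate motives split by $M$} is the smallest full additive subcategory of $\DM(K,\Lambda)$ that is closed under extensions and contains $\Lambda[E](n)$ for all $n\in\Z$ and all finite subextensions $E$ of $M/K$. For $M=K$ its objects are called \emph{mixed Tate motives}.
\end{idefin}

\begin{iconj}[{\cite[Conjecture 9.2]{P11}}]\label{conj}
Let $X,Y\in\MAT(M/K,\Lambda)$ and let $i\geq 2$. Every morphism $X\to Y[i]$ is a composite
\[
X\to Y_1[1]\to Y_2[2]\to\dots\to Y_{i-1}[i-1]\to Y[i]
\]
with $Y_1,\dots,Y_{i-1}\in\MAT(M/K,\Lambda)$.
\end{iconj}

This is the main conjecture of \cite{P11}, where it is also called the silly filtration conjecture. Suppose that $K$ is a number field. For $\Lambda=\Q$ there are no nonzero morphisms of degree at least two, by Borel's theorem. This is the basis of the rational theory \cite{Le,DG,Wi}. For $\Lambda=\Z$ there are many, since $H^2(K,\Z(n))$ agrees with the infinite group $K_{2n-2}(K)$ up to $2$-torsion when $n\geq2$. Integral Tate motives were described by Spitzweck \cite{Sp} as representations of a derived group scheme.

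The known cases with torsion coefficients rely on roots of unity. If $p$ is a prime and $\mu_p\subset K$, the conjecture for $M=K$ and $\Lambda=\Z/p$ is equivalent to the Koszulity of the Milnor ring of $K$ modulo $p$ \cite{P11}. Positselski proved this Koszulity for global fields in \cite{P14}. That paper also gives the conjecture for $M/K$ cyclic of degree $p$, under a further assumption if $p=2$. When $\mu_p\not\subset K$ no such reformulation is available, as the introduction of \cite{P11} points out. To our knowledge, the conjecture was open for Tate motives over $\Q$ with integral coefficients, and even with coefficients in $\Z/p$ for general $p$. We prove it for all number fields.

\begin{ithm}[Theorem \ref{thm:main}]\label{ithm:main}
Let $K$ be a number field, let $M/K$ be a Galois extension and let $\Lambda$ be a commutative ring. Then Conjecture \ref{conj} holds. The category $\cM=\MAT(M/K,\Lambda)$ is exact, the maps
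\[
\Ext^i_{\cM}(X,Y)\longrightarrow\Hom_{\DM(K,\Lambda)}(X,Y[i])
\]
are bijective for all $X,Y\in\cM$ and $i\geq0$, and $D^b(\cM)$ is equivalent to the triangulated subcategory of $\DM(K,\Lambda)$ generated by $\cM$.
\end{ithm}

For example, the classes of order $691$ in $K_{22}(\Z)$ are Yoneda products of two extensions of integral mixed Tate motives over $\Q$.

For $\Lambda=\Z/m$, the category $\cM$ is identified in \cite{P11} with an elementary one. Let $\cF$ be the category of finitely filtered discrete $G_K$-modules over $\Z/m$ whose $n$-th graded piece is $\mu_m^{\otimes n}$ tensored with a finitely generated permutation module for $\Gal(M/K)$. A short sequence in $\cF$ is exact if it is split exact on graded pieces. Combining this identification with Theorem \ref{ithm:main} gives the following.

\begin{icor}
Over a number field, the triangulated category generated by $\MAT(M/K,\Z/m)$ is equivalent to $D^b(\cF)$. The group $\Ext^i_{\cF}(\Z/m,\mu_m^{\otimes n})$ is $H^i(G_K,\mu_m^{\otimes n})$ if $i\leq n$, and is zero otherwise.
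\end{icor}

To prove Theorem \ref{ithm:main}, one must kill a morphism $X\to Y[i]$ by embedding $Y$ in a larger motive. We do so by tensoring $Y$ with integral forms of the classical logarithm motive \cite{De}. These \emph{logarithmic motives} are attached to a prime $p$ and a finite Galois-stable subset $\Sigma\subset M^\times$. Their $p$-adic realizations consist of integer-valued polynomials on the torsor of $p$-power roots of the elements of $\Sigma$.

\begin{ithm}[Theorem \ref{thm:efface}]\label{ithm:efface}
Let $K$ be a number field, let $Y\in\MAT(M/K,\Z)$ and let $i\geq2$. Every morphism $\Z\to Y[i]$ vanishes in $Y\otimes\LL_1\otimes\dots\otimes\LL_s[i]$ for suitable logarithmic motives $\LL_1,\dots,\LL_s$.
\end{ithm}

This is an integral counterpart of Goncharov's freeness conjecture \cite{Go}, according to which no cohomology survives above degree one once the Kummer classes are killed. The idea of approaching Koszulity through a statement of this kind is due to Positselski \cite{P05}. The proof has two independent steps.

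\subsection*{Vanishing modulo $p$}
The degree filtration on integer-valued polynomials produces a Koszul complex in Galois cohomology modulo $p$. We show that it is exact in degrees at least two. Locally, this holds because a polynomial ring has no zero divisors. Globally, Poitou--Tate duality lets us write the remaining classes as symbols whose first factor ramifies only at places of our choice. For $M=K\supset\mu_{2p}$, this exactness is a form of the module Koszulity theorem of \cite[\S4]{P14}, proved there with Gr\"obner bases.

\subsection*{Bounding the exponent}
Rational and modulo $p$ information together do not give the integral statement, because neither detects a copy of $\Q_p/\Z_p$ in degree two. This is a real concern, since the $p$-primary part of $H^2(K,\Z(n))$ has infinite exponent for $n\geq2$. We therefore allow ramification only at the places that do not split completely in a fixed layer of the cyclotomic $\Z_p$-extension. There are enough such places for the first step. On the other hand, their norms stay $p$-adically away from the roots of unity, so the groups that occur have finite exponent. A divisible group of finite exponent is zero.

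Auxiliary primes were used to produce $K(\pi,1)$ properties of Galois groups by Schmidt \cite{Sc}. Sets of primes of positive density that retain the Hasse principle and the Grunwald--Wang theorem were studied by Ivanov \cite{Iv}. In our setting the auxiliary primes cannot be avoided: the analogue of Theorem \ref{ithm:main} fails for integral mixed Tate motives over $\Z[1/13]$ (Proposition \ref{prop:counter}).

\medskip
\paragraph*{\textbf{Linear overview}}
Section \ref{sec:motives} collects the results we use and compares motivic with $p$-adic cohomology. Section \ref{sec:log} constructs the logarithmic motives and the Koszul differential. Section \ref{sec:places} studies the sets of places described above. The vanishing theorem for Galois lattices (Theorem \ref{thm:lattices}) is proved in Section \ref{sec:vanishing}, and Section \ref{sec:proof} deduces the main results from it. Section \ref{sec:integers} treats the rings $\Z[1/\ell]$.

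\section{Mixed Artin--Tate motives and their realizations}\label{sec:motives}

From now on $K$ is a number field. Algebraic extensions of $K$ are taken inside a fixed algebraic closure, and $G_E$ denotes the absolute Galois group of $E$.

\subsection{The exact category}

\begin{notation}
For $Y\in\DM(K,\Lambda)$ put $\HM^i(Y)\coloneqq\Hom(\Lambda,Y[i])$. If $\Omega$ is a finite $G_K$-set, $\Lambda[\Omega]$ is the motive of the corresponding finite \'etale $K$-scheme. These motives are self-dual and satisfy $\Lambda[\Omega]\otimes\Lambda[\Omega']=\Lambda[\Omega\times\Omega']$. We have $\HM^i(\Lambda[E](n))=H^i(E,\Lambda(n))$. For $Y\in\DM(K,\Z)$ there is a natural exact sequence
\begin{equation}\label{eq:UCT}
0\to\HM^i(Y)\otimes\Lambda\to\HM^i(Y\otimes\Lambda)\to\Tor_1^{\Z}(\HM^{i+1}(Y),\Lambda)\to0 .
\end{equation}
\end{notation}

\begin{recollection}\label{rec:motivic}
Let $E$ be a number field.
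\begin{enumerate}
\item We have $H^i(E,\Z(n))=0$ if $n<0$ or $i>n$. For $n=0,1$ the only nonzero groups are $H^0(E,\Z(0))=\Z$ and $H^1(E,\Z(1))=E^\times$. See \cite{MVW}.
\item If $n\geq1$ and $i\neq1$, then $H^i(E,\Z(n))$ is torsion. This follows from Borel's work \cite{Bo}; see \cite[\S1]{DG}.
\item If $n\geq0$ and $i\leq n$, then $H^i(E,\Z/m(n))\to H^i(G_E,\mu_m^{\otimes n})$ is bijective. This is the Beilinson--Lichtenbaum conjecture, now a theorem \cite{SV,Vo}.
\end{enumerate}
\end{recollection}

\begin{lem}\label{lem:basic}
The category $\cM=\MAT(M/K,\Lambda)$ is closed under tensor products and duals, and $\Hom(X,Y[i])=0$ for $X,Y\in\cM$ and $i<0$. If $\Lambda=\Z$, then $\HM^i(Y)$ is torsion for $Y\in\cM$ and $i\geq2$.
\end{lem}

\begin{proof}
Each assertion can be checked on the generators. Only the vanishing needs an argument. For $n\geq1$ and $i\leq0$, the group $H^i(E,\Z(n))$ is torsion, and its $m$-torsion is a quotient of $H^{i-1}(E,\Z/m(n))=0$. Hence it vanishes. By \eqref{eq:UCT} we get $H^i(E,\Lambda(n))=0$ for all $i<0$ and all $n$.
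\end{proof}

\begin{recollection}\label{rec:exact}
By Lemma \ref{lem:basic}, the distinguished triangles with all three terms in $\cM$ make $\cM$ an exact category. There are maps
\[
\theta^i\colon\Ext^i_{\cM}(X,Y)\to\Hom(X,Y[i]),
\]
compatible with composition and bijective for $i\leq1$. They are induced by a triangulated functor $D^b(\cM)\to\DM(K,\Lambda)$ extending the inclusion. See \cite[Appendices A and D]{P11}.
\end{recollection}

The following criterion is standard.

\begin{lem}\label{lem:criterion}
Assume that every morphism $X\to Y[i]$ with $X,Y\in\cM$ and $i\geq2$ is killed by some admissible monomorphism $Y\to Y'$ of $\cM$. Then Conjecture \ref{conj} holds for $\cM$, every $\theta^i$ is bijective, and $D^b(\cM)\to\DM(K,\Lambda)$ is fully faithful.
\end{lem}

\begin{proof}
A morphism $X\to Y[i]$ killed by $Y\to Y'$ factors through $(Y'/Y)[i-1]$. By induction it is a composite of morphisms of degree one. In particular $\theta^i$ is surjective.

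Suppose that $\theta^{i-1}$ is bijective for all pairs of objects, and let $\alpha\in\ker\theta^i$. There is a short exact sequence $Y\to Y'\to Y''$ such that $\alpha$ is the boundary of some $\alpha''\in\Ext^{i-1}_{\cM}(X,Y'')$. Then $\theta^{i-1}(\alpha'')$ lifts to $\Hom(X,Y'[i-1])$. Hence $\alpha''$ lifts to $\Ext^{i-1}_{\cM}(X,Y')$, and $\alpha=0$. Full faithfulness follows because $\cM$ generates $D^b(\cM)$.
\end{proof}

\begin{recollection}\label{rec:twists}
Let $\Lambda=\Z$. The group $\Hom(\Z[\Omega](a),\Z[\Omega'](b)[i])$ vanishes if $b<a$, and also if $b=a$ and $i\neq0$. Consequently, as in \cite{Le}, every $Y\in\cM$ has a finite functorial decreasing filtration by admissible subobjects $Y_{\geq n}$ whose graded pieces have the form $\gr^nY=\Z[\Omega_n](n)$. The \emph{twists} of $Y$ are the integers $n$ with $\gr^nY\neq0$.
\end{recollection}

\subsection{Galois cohomology}

Fix a prime $p$. Let $E$ be a number field and let $S$ be a set of places of $E$, finite or not, containing the archimedean places and those above $p$. We write $G_{E,S}$ for the Galois group of the maximal extension of $E$ unramified outside $S$. A set of places of a subfield of $E$ is identified with the set of places above it. Cohomology is continuous cohomology, and $c_v$ denotes the restriction of a class $c$ to the completion $E_v$. The Kummer class of $a\in E^\times$ in $H^1(G_E,\mu_p)$ is written $(a)$.

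\begin{recollection}[{Poitou--Tate duality, \cite[\S8.6 and \S9.2]{NSW}}]\label{rec:PT}
Let $A$ be a finite $p$-primary $G_{E,S}$-module with Cartier dual $A'$, and let $S_0\subset S$ be finite.
\begin{enumerate}
\item A family $(e_v)\in\bigoplus_{v\in S_0}H^1(E_v,A)$ comes from $H^1(G_{E,S},A)$ if and only if $\sum_{v\in S_0}\inv_v(e_v\cup y_v)=0$ for every $y\in H^1(G_{E,S},A')$ that is locally trivial on $S\setminus S_0$.
\item The localization map on $H^2(G_{E,S},A)$ takes values in $\bigoplus_{v\in S}H^2(E_v,A)$. Its kernel is dual to the group of classes in $H^1(G_{E,S},A')$ that are locally trivial on $S$. Its projection to $\bigoplus_{v\in S_0}H^2(E_v,A)$ is surjective if $S\setminus S_0$ contains a finite place.
\item For $i\geq3$, we have $H^i(G_{E,S},A)\simeq\bigoplus_{v\text{ real}}H^i(E_v,A)$.
\end{enumerate}
\end{recollection}

\begin{recollection}\label{rec:Soule}
Let $S$ be finite. The cohomology groups of finite $p$-primary $G_{E,S}$-modules are finite, so $H^i(G_{E,S},\Z_p(n))=\varprojlim_kH^i(G_{E,S},\Z/p^k(n))$. In particular this group is killed by $2$ for $i\geq3$. Kummer theory gives $H^1(G_{E,S},\Q_p(1))=\cO_{E,S}^\times\otimes\Q_p$. For $n\geq2$, theorems of Soul\'e \cite{So79,So81} say that $H^2(G_{E,S},\Z_p(n))$ is finite and that the realization map identifies $H^1(E,\Z(n))\otimes\Q_p$ with $H^1(G_{E,S},\Q_p(n))$. See also \cite[Chapter VI]{We}.
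\end{recollection}

\subsection{The $p$-adic realization}

Until the end of Section \ref{sec:vanishing} we fix, besides $p$, a finite Galois extension $L/K$. We put
\[
\cM\coloneqq\MAT(L/K,\Z)\qquad\text{and}\qquad L'\coloneqq L(\mu_{2p}).
\]
A Galois module or a cohomology class is \emph{finitely ramified} if it is inflated from $G_{K,S}$ for some finite $S$.

\begin{defin}
An \emph{Artin--Tate lattice} is a finitely ramified continuous representation $T$ of $G_K$ on a free $\Z_p$-module of finite rank, with a finite decreasing filtration $T_{\geq n}$ such that $\gr^nT\simeq\Z_p[\Omega_n](n)$ for finite $\Gal(L/K)$-sets $\Omega_n$.
\end{defin}

There are no nonzero equivariant maps between graded pieces of different twists. Hence the filtration is unique and is preserved by all equivariant maps.

\begin{recollection}
The $p$-adic realization is a triangulated tensor functor on geometric motives; see \cite{Ivo} and \cite[\S7.2]{CD}. Geometric motives spread out over a ring of $S$-integers, so their realizations are finitely ramified. We obtain an exact tensor functor $T_p$ from $\cM$ to Artin--Tate lattices, with $T_p(Y_{\geq n})=(T_pY)_{\geq n}$. For $A=\Z$, $\Z/p^k$ or $\Q_p/\Z_p$ there are natural maps
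\[
\rho\colon\HM^i(Y\otimes A)\to H^i(G_K,T_pY\otimes A),
\]
compatible with long exact sequences. We denote by $\beta$ the Bockstein maps
\[
\HM^{i-1}(Y\otimes\Q_p/\Z_p)\to\HM^i(Y)\quad\text{and}\quad H^{i-1}(G_{K,S},T\otimes\Q_p/\Z_p)\to H^i(G_{K,S},T).
\]
The first one has kernel $\HM^{i-1}(Y)\otimes\Q_p/\Z_p$, and its image is the $p$-primary torsion subgroup.
\end{recollection}

\begin{lem}\label{lem:BL}
Let $n\geq0$ and let $Y\in\cM$ have twists at least $n$. If $A=\Z/p^k$ or $\Q_p/\Z_p$, then $\rho$ is bijective in degrees at most $n$ and injective in degree $n+1$.
\end{lem}

\begin{proof}
For $Y=\Z[E](a)$ with $a\geq n$, this follows from Recollection \ref{rec:motivic} and Shapiro's lemma. The statement is preserved by extensions, by the five lemma.
\end{proof}

\begin{lem}\label{lem:divide}
Let $Y\in\cM$ have twists at least $1$. Let $\eta\in\HM^1(Y)$ and $\xi\in H^1(G_K,T_pY)$ satisfy $\rho(\eta)=p^k\xi$. Then there is $\eta'\in\HM^1(Y)$ with $p^k\eta'=\eta$ and $\rho(\eta')=\xi$.
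\end{lem}

\begin{proof}
By Lemma \ref{lem:BL}, the image of $\eta$ in $\HM^1(Y\otimes\Z/p^k)$ vanishes. Write $\eta=p^k\eta_1$. The class $\xi-\rho(\eta_1)$ is killed by $p^k$, so it is the boundary of an element of $H^0(G_K,T_pY/p^k)$. By Lemma \ref{lem:BL} again, it equals $\rho(\tau)$, where $\tau$ is the boundary of an element of $\HM^0(Y\otimes\Z/p^k)$. Take $\eta'=\eta_1+\tau$.
\end{proof}

\begin{lem}\label{lem:H1}
Let $Y\in\cM$ have twists at least $1$. The image of $\HM^1(Y)\otimes\Q_p$ in $H^1(G_K,T_pY\otimes\Q)$ is the space of finitely ramified classes.
\end{lem}

\begin{proof}
An element of $\HM^1(Y)$ defines an extension in $\cM$, whose realization is finitely ramified. This gives one inclusion. If $Y$ has a single twist, the other follows from Recollection \ref{rec:Soule}.

Suppose that the lemma holds for the outer terms of an exact sequence $Y'\to Y\to Y''$, and let $\xi$ be a finitely ramified class for $Y$. Its image for $Y''$ comes from $\HM^1(Y'')\otimes\Q_p$. It lifts to $\HM^1(Y)\otimes\Q_p$ because $\HM^2(Y')$ is torsion. After subtracting the realization of a lift, we may assume that $\xi$ comes from a class $\xi'$ for $Y'$. At almost all places, inertia acts trivially on $T_pY$ and $\xi$ restricts to the zero homomorphism on inertia. The same then holds for $\xi'$. So $\xi'$ is finitely ramified, and we conclude by the case of $Y'$.
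\end{proof}

The next proposition carries vanishing statements back from Galois cohomology to motives.

\begin{prop}\label{prop:back}
Let $i\geq2$, let $Y\in\cM$ have twists at least $i-1$, and let $x\in\HM^{i-1}(Y\otimes\Q_p/\Z_p)$. Assume that for some finite $S$ the class $\rho(x)$ is inflated from a class $x_S\in H^{i-1}(G_{K,S},T_pY\otimes\Q_p/\Z_p)$ with $\beta(x_S)=0$. Then $\beta(x)=0$.
\end{prop}

\begin{proof}
We may enlarge $S$ so that $L/K$ is unramified outside $S$. By assumption, $x_S$ lifts to $H^{i-1}(G_{K,S},T_pY\otimes\Q)$. If $i\geq3$, this group vanishes by Recollection \ref{rec:Soule}. Then $\rho(x)=0$, and $x=0$ by Lemma \ref{lem:BL}. If $i=2$, Lemma \ref{lem:H1} shows that $\rho(x)$ lies in $\rho(\HM^1(Y)\otimes\Q_p/\Z_p)$. By Lemma \ref{lem:BL}, $x$ lies in $\HM^1(Y)\otimes\Q_p/\Z_p$, which is the kernel of $\beta$.
\end{proof}

\section{Logarithmic motives}\label{sec:log}

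\subsection{Integer-valued polynomials}

Fix a generator $\zeta$ of $\Z_p(1)$ and let $\chi\colon G_K\to\Z_p^\times$ be the cyclotomic character. For each $a\in L^\times$ choose a compatible system $\tilde a$ of $p$-power roots of $a$. Define $\kappa_a\colon G_K\to\Z_p$ by $g(\tilde a)=\widetilde{ga}\cdot\zeta^{\kappa_a(g)}$.

\begin{construction}\label{con:log}
Let $\Sigma\subset L^\times$ be a finite $G_K$-stable subset. The group $G_K$ acts on the set of families, indexed by $a\in\Sigma$, of compatible systems of $p$-power roots of $a$. Writing such a family as $(\tilde a\,\zeta^{x_a})_{a\in\Sigma}$ identifies this set with $\Z_p^\Sigma$. The induced action on functions is given by
\begin{equation}\label{eq:action}
g\cdot x_a=\chi(g)^{-1}\big(x_{ga}-\kappa_a(g)\big).
\end{equation}
It preserves the ring
\[
\Log_\Sigma\coloneqq\{f\in\Q_p[x_a:a\in\Sigma]\ \mid\ f(\Z_p^\Sigma)\subset\Z_p\}
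\]
and the submodules $\Log_\Sigma^{\leq j}$ of polynomials of degree at most $j$.

Let $\Sigma^{(j)}$ be the $\Gal(L/K)$-set of multi-indices $J\in\mathbb N^\Sigma$ with $\sum_aJ_a=j$. The products $\binom xJ=\prod_a\binom{x_a}{J_a}$ of degree at most $j$ form a $\Z_p$-basis of $\Log_\Sigma^{\leq j}$. Comparing leading terms in \eqref{eq:action} gives
\begin{equation}\label{eq:graded}
\Log_\Sigma^{\leq j}/\Log_\Sigma^{\leq j-1}\simeq\Z_p[\Sigma^{(j)}](-j).
\end{equation}
Thus $\Log_\Sigma^{\leq j}$ is an Artin--Tate lattice with twists in $[-j,0]$. For an infinite $G_K$-stable subset $\Sigma\subset L^\times$, we define the same objects by taking the union over finite stable subsets.
\end{construction}

\subsection{The motivic lift}

\begin{prop}\label{prop:lift}
Let $\Sigma\subset L^\times$ be finite and $G_K$-stable, and let $j\geq0$. There is an admissible monomorphism $\Z\to\LL_j$ in $\cM$ whose $p$-adic realization is isomorphic to the inclusion $\Z_p\to\Log_\Sigma^{\leq j}$.
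\end{prop}

\begin{proof}
The inclusion $\Sigma\subset L^\times$ is a unit on the \'etale scheme defined by $\Sigma$, hence an element of $\Hom(\Z[\Sigma](-1),\Z[1])$. By \eqref{eq:action}, this element or its opposite classifies an extension $\Z\to\cK\to\Z[\Sigma](-1)$ with realization $\Log_\Sigma^{\leq1}$. Its symmetric powers in $\DM(K,\Q)$ sit in triangles
\begin{equation}\label{eq:sym}
\Sym^{j-1}\cK_\Q\to\Sym^j\cK_\Q\to\Q[\Sigma^{(j)}](-j),
\end{equation}
which realize to the degree filtration of $\Log_\Sigma\otimes\Q$.

We construct by induction an object $\LL_j$ with twists in $[-j,0]$, together with isomorphisms
\[
\varphi_j\colon T_p\LL_j\simeq\Log_\Sigma^{\leq j}\qquad\text{and}\qquad\psi_j\colon\LL_j\otimes\Q\simeq\Sym^j\cK_\Q
\]
such that $\psi_j$ realizes to $\varphi_j\otimes\Q$. Start from $\LL_0=\Z$. Given $\LL_{j-1}$, put $P=\Z[\Sigma^{(j)}](-j)$ and $Y=P^\vee\otimes\LL_{j-1}$. The twists of $Y$ are at least $1$. The extension $\Log_\Sigma^{\leq j}$ has a class $\xi\in H^1(G_K,T_pY)$, and \eqref{eq:sym} has a class $\sigma\in\HM^1(Y)\otimes\Q$ that realizes to $\xi\otimes1$. Hence there are an integer $N\geq1$ and $\eta\in\HM^1(Y)$ with $\eta\otimes1=N\sigma$ and $\rho(\eta)=N\xi$. By Lemma \ref{lem:divide}, we may take $N$ prime to $p$.

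Let $\LL_j$ be the extension of $P$ by $\LL_{j-1}$ with class $\eta$. Multiplication by $N$ is invertible on $T_pP$ and on $P\otimes\Q$. So $\varphi_{j-1}$ and $\psi_{j-1}$ extend to isomorphisms $\varphi_j$ and $\psi_j$ that induce multiplication by $N$ on the quotient. The realization of $\psi_j$ differs from $\varphi_j\otimes\Q$ by an equivariant map $T_pP\to\Log_\Sigma^{\leq j-1}\otimes\Q$. This map is zero because the two sides have no twist in common.
\end{proof}

\begin{defin}
For each triple $(p,\Sigma,j)$ we choose one motive as in Proposition \ref{prop:lift}, taking for $L$ the field $K(\Sigma)$. We call it a \emph{logarithmic motive} and denote it by $\LL(p,\Sigma,j)$. The map $\Z\to\LL(p,\Sigma,j)$ is its \emph{unit}.
\end{defin}

\subsection{The Koszul differential}

\begin{construction}\label{con:d}
Let $\Sigma\subset L^\times$ be $G_K$-stable. Put $\Gamma_\Sigma^j\coloneqq\F_p[\Sigma^{(j)}]$, with $\Gamma^{-1}_\Sigma=0$, and write $x^{[J]}$ for its basis vectors. By \eqref{eq:graded}, the graded ring of $\Log_\Sigma/p$ is the divided power algebra $\bigoplus_j\Gamma^j_\Sigma(-j)$. Put
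\[
B_\Sigma^j\coloneqq\big(\Log_\Sigma^{\leq j}/\Log_\Sigma^{\leq j-2}\big)\otimes\F_p .
\]
For $m\in\Z$ there is an exact sequence
\begin{equation}\label{eq:twostep}
0\to\Gamma_\Sigma^{j-1}(m+1)\to B^j_\Sigma(m+j)\to\Gamma_\Sigma^j(m)\to0 .
\end{equation}
Let $H$ be a closed subgroup of $G_K$, or a quotient of such a subgroup through which the actions on $L$, $\Z_p(1)$ and $\Log_\Sigma$ factor. The \emph{Koszul differential} is the boundary map
\[
d\colon H^i(H,\Gamma_\Sigma^j(m))\to H^{i+1}(H,\Gamma_\Sigma^{j-1}(m+1)).
\]
It commutes with restriction and corestriction. It is the first differential in the spectral sequence of the cochain algebra of $H$ with coefficients in $\bigoplus_n(\Log_\Sigma/p)(n)$, filtered by degree. This filtration is multiplicative. Hence $d^2=0$, and $d$ is a graded derivation for the cup product. If $a\in\Sigma$ is fixed by $H$, then $x_a\in H^0(H,\Gamma^1_\Sigma)$, and \eqref{eq:action} gives
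\begin{equation}\label{eq:dx}
dx_a=-(a).
\end{equation}
\end{construction}

Let $\partial_a\colon\Gamma_\Sigma^j\to\Gamma_\Sigma^{j-1}$ be the map that lowers the index $J_a$ of $x^{[J]}$ by one, and sends $x^{[J]}$ to zero if $J_a=0$. We use $\zeta$ to identify the underlying vector spaces of Tate twists.

\begin{lem}\label{lem:action}
Let $g\in G_{L'}$. Then $g$ acts trivially on the outer terms of \eqref{eq:twostep}, and the map $\Gamma_\Sigma^j\to\Gamma_\Sigma^{j-1}$ induced by $g-1$ is $-\sum_a\kappa_a(g)\partial_a$. Consequently:
\begin{enumerate}
\item the action of $G_K$ on \eqref{eq:twostep} factors through $\Gal(L'(\Sigma^{1/p})/K)$;
\item if $\Sigma$ is finite and $\kappa_a(g)\not\equiv0\pmod p$ for some $a\in\Sigma$, then the image of $g-1$ on $B^j_\Sigma(m+j)$ is the submodule $\Gamma_\Sigma^{j-1}(m+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $c=\chi(g)^{-1}\in1+2p\Z_p$. Modulo integer-valued polynomials of degree at most $n-2$, we have
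\[
\binom{cy}{n}\equiv c^n\binom yn+(n-1)c^{n-2}\binom c2\binom y{n-1},\qquad
\binom{x-\kappa}{n}\equiv\binom xn-\kappa\binom x{n-1}.
\]
These follow by expanding $((1+t)^c)^y$ and $(1+t)^x(1+t)^{-\kappa}$. Since $c\equiv1$ and $\binom c2\equiv0$ modulo $p$, the formula for $g-1$ follows from \eqref{eq:action}, and so does (1). For (2), the transpose of $\sum_a\kappa_a(g)\partial_a$ is multiplication by the nonzero linear form $\sum_a\kappa_a(g)t_a$ in the polynomial ring $\F_p[t_a:a\in\Sigma]$. This multiplication is injective.
\end{proof}

\section{Admissible sets of places}\label{sec:places}

Let $K_\infty/K$ be the cyclotomic $\Z_p$-extension and let $K_r$ be its layer of degree $p^r$. Let $\cS_r$ be the set of places of $K$ that are archimedean or do not split completely in $K_r$.

\medskip\noindent
We say that $\cS=\cS_r$ is \emph{admissible} if it contains the places above $p$ and the places ramified in $L$, and if $[L'K_r:L']\geq p^2$. No finite place splits completely in $K_\infty$. Hence every finite set of places lies in an admissible set.

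In this section and the next, $\cS=\cS_r$ is admissible and $E$ is any field with $K\subset E\subset L$.

\subsection{Local-global principles}

\begin{defin}
An \emph{elementary extension} of $E$ is a finite Galois extension $N/E$ that is unramified outside $\cS$, contains $L'$, and is such that $\Gal(N/L')$ is killed by $p$.
\end{defin}

A compositum of two elementary extensions is elementary.

\begin{lem}\label{lem:cheb}
Let $N/E$ be elementary. Every $\sigma\in\Gal(N/E)$ is a Frobenius element at infinitely many places of $E$ in $\cS$.
\end{lem}

\begin{proof}
The group $\Gal(L'K_r/L')$ is cyclic of order at least $p^2$, so $K_r\not\subset N$. Thus $\sigma$ has an extension to $NK_r$ that is nontrivial on $K_r$. Apply Chebotarev's theorem to this extension of $\sigma$. The resulting places lie above places of $K$ that do not split completely in $K_r$.
\end{proof}

\begin{lem}\label{lem:inflate}
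Let $N/E$ be elementary and let $y\in H^1(G_{E,\cS},\F_p(m))$. Assume that $y_v=0$ for almost all $v\in\cS$ that split completely in $N$. Then $y$ is inflated from $\Gal(N/E)$.
\end{lem}

\begin{proof}
The restriction of $y$ to $L'$ is a $G_{E,\cS}$-equivariant homomorphism. Its kernel defines an elementary extension of $E$. Let $N'$ be the compositum of this extension with $N$. If $N'\neq N$, apply Lemma \ref{lem:cheb} to a nontrivial element of $\Gal(N'/N)$. We obtain infinitely many $v\in\cS$ that split completely in $N$ and have $y_v\neq0$, a contradiction. So $y$ restricts to zero over $N$.
\end{proof}

\begin{prop}\label{prop:hasse}
Let $\Omega$ be a finite $\Gal(L/E)$-set, let $m\in\Z$ and put $A=\F_p[\Omega](m)$.
\begin{enumerate}
\item A class in $H^1(G_{E,\cS},A)$ that is locally trivial at almost all $v\in\cS$ is zero.
\item For finite $S\subset\cS$, the map $H^1(G_{E,\cS},A)\to\bigoplus_{v\in S}H^1(E_v,A)$ is surjective.
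\item The map $H^2(G_{E,\cS},A)\to\bigoplus_{v\in\cS}H^2(E_v,A)$ is injective.
\item Every class in $H^1(G_{E,\cS},\mu_p)$ is the Kummer class of an $\cS$-unit of $E$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), Shapiro's lemma reduces us to $A=\F_p(m)$. By Lemma \ref{lem:inflate} the class is inflated from $\Gal(L'/E)$, and by Lemma \ref{lem:cheb} it vanishes on every cyclic subgroup. Its restriction to $\Gal(L'/E(\mu_p))$ is a homomorphism, and is therefore zero. This subgroup has index prime to $p$, so the class vanishes.

The Cartier dual of $A$ is $\F_p[\Omega](1-m)$. Hence (2) and (3) follow from (1) and Recollection \ref{rec:PT}. By (1) for $A=\F_p$ and class field theory, the $\cS$-class group of $E$ has order prime to $p$. Kummer theory then gives (4).
\end{proof}

\subsection{Symbols with controlled ramification}

The next statement is a variant of the classical construction of symbols with prescribed local components; compare \cite{Ta}.

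\begin{prop}\label{prop:symbol}
Let $N/E$ be elementary. Let $S\subset\cS$ be a finite set of places of $E$ containing the archimedean places, those above $p$ and those ramified in $N$. Let $u\in H^2(G_{E,\cS},\F_p(m))$ be locally trivial on $S$. Then $u=e\cup(a)$, where $a$ is an $\cS$-unit of $E$ and $e\in H^1(G_{E,\cS},\F_p(m-1))$ satisfies:
\begin{enumerate}
\item $e$ is locally trivial on $S$;
\item $e$ ramifies only at places that split completely in $N$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R$ be the finite set of places $v\in\cS$ with $u_v\neq0$. It is disjoint from $S$. If $R$ is empty, then $u=0$ by Proposition \ref{prop:hasse}(3) and we take $e=0$. Assume that $R$ is not empty. By Proposition \ref{prop:hasse}(2) and (4), there is an $\cS$-unit $a$ whose valuation is prime to $p$ at each place of $R$. The field $N_a=N(a^{1/p})$ is an elementary extension of $E$. It differs from $N$ because it ramifies at $R$, so $(a)$ identifies $\Gal(N_a/N)$ with $\mu_p$.

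Let $S'$ be the union of $S$ and the places where $a$ is not a unit. It contains $R$. For $v\in R$, cup product with $(a)$ maps the unramified subgroup of $H^1(E_v,\F_p(m-1))$ bijectively onto $H^2(E_v,\F_p(m))$. Let $e_v$ be the unramified class with $e_v\cup(a)=u_v$. For $v\in S'\setminus R$ put $e_v=0$. Let $Q$ be the set of places in $\cS\setminus S'$ that split completely in $N_a$.

We claim that $(e_v)_{v\in S'}$ comes from a class $e\in H^1(G_{E,S'\cup Q},\F_p(m-1))$. We use Recollection \ref{rec:PT}(1). Let $y\in H^1(G_{E,S'\cup Q},\F_p(2-m))$ be locally trivial on $Q$. By Lemma \ref{lem:inflate}, it is inflated from $\Gal(N_a/E)$. Its restriction to $\Gal(N_a/N)$ is an equivariant map $\mu_p\to\F_p(2-m)$, that is, an element $\lambda\in H^0(G_E,\F_p(1-m))$. The class $y-(a)\cup\lambda$ is inflated from $\Gal(N/E)$. It is therefore unramified at $R$, where it pairs to zero with $e_v$. Hence
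\[
\sum_{v\in S'}\inv_v(e_v\cup y_v)=\sum_{v\in R}\inv_v\big(e_v\cup(a)\cup\lambda\big)=\sum_{v}\inv_v(u\cup\lambda)=0
\]
by the reciprocity law. This proves the claim.

The class $e$ satisfies (1), and it satisfies (2) because it is unramified outside $Q$. It remains to compare $u$ with $e\cup(a)$. They agree at the places of $S'$ by construction. At the other places $u$ is trivial. So is $e\cup(a)$: on $Q$ the element $a$ is a local $p$-th power, and outside $S'\cup Q$ both factors are unramified. We conclude by Proposition \ref{prop:hasse}(3).
\end{proof}

\subsection{Finiteness of the exponent}

\begin{notation}
Let $A$ be a finitely generated $\Z_p$-module with a finitely ramified continuous action of $G_{E,\cS}$. Put
\[
\HS^i(E,A)\coloneqq\varinjlim_SH^i(G_{E,S},A),
\]
where $S$ runs over the sufficiently large finite subsets of $\cS$. We extend this to filtered unions of such modules by taking colimits. These groups have long exact sequences and satisfy Shapiro's lemma. For torsion $A$ they are the groups $H^i(G_{E,\cS},A)$.
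\end{notation}

\begin{prop}\label{prop:exponent}
For $i\geq2$ and $m\geq2$, the group $\HS^i(E,\Z_p(m))$ is killed by a power of $p$.
\end{prop}

\begin{proof}
For $i\geq3$ it is a $\Z_p$-module killed by $2$. Let $i=2$. Fix a finite $S_0\subset\cS$ containing the archimedean places and those above $p$. For finite $S$ with $S_0\subset S\subset\cS$, the localization sequence in \'etale cohomology gives an exact sequence
\[
H^2(G_{E,S_0},\Z_p(m))\to H^2(G_{E,S},\Z_p(m))\to\bigoplus_{w\in S\setminus S_0}\Z_p/(q_w^{m-1}-1),
\]
where $q_w$ is the cardinality of the residue field. The first group is finite by Recollection \ref{rec:Soule}. So it suffices to bound the $p$-adic valuation of $q_w^{m-1}-1$.

Let $v$ be the place of $K$ below $w$. Then $q_w^{m-1}-1$ divides $q_v^{[L:K](m-1)}-1$. The Frobenius at $v$ is nontrivial on $K_r$, so $q_v$ belongs to the compact set $C=\chi(G_K\setminus G_{K_r})$. This set contains no root of unity, since an element $g$ with $\chi(g)$ of finite order acts trivially on $K_\infty$. The continuous function $q\mapsto q^{[L:K](m-1)}-1$ therefore does not vanish on $C$, and its valuation is bounded there.
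\end{proof}

\begin{lem}\label{lem:H90}
For $n\geq1$, the map $\HS^n(E,\Z_p(n))\to\HS^n(E,\F_p(n))$ is surjective.
\end{lem}

\begin{proof}
For $n=1$ this follows from Proposition \ref{prop:hasse}(4). For $n\geq2$ the obstruction lies in $\HS^{n+1}(E,\Z_p(n))$. By Recollection \ref{rec:PT}(3), this is a sum of copies of $H^{n+1}(\Gal(\mathbb C/\R),\Z_p(n))$. That group is zero because $n+1$ and $n$ have different parities.
\end{proof}

\section{The vanishing theorem for lattices}\label{sec:vanishing}

Let $U\subset L^\times$ be the set of all $\cS$-units of $L$. Put $\Log\coloneqq\Log_U$ and $\Gamma^j\coloneqq\Gamma^j_U$. These are $G_{K,\cS}$-modules. From now on $\Sigma$ denotes a finite $G_K$-stable subset of $U$. For $i\geq2$, $j\geq0$ and $m\in\Z$ we consider the complex
\[
H^{i-1}(H,\Gamma^{j+1}(m-1))\xrightarrow{\ d\ }H^i(H,\Gamma^j(m))\xrightarrow{\ d\ }H^{i+1}(H,\Gamma^{j-1}(m+1)).\tag{$*$}
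\]

\subsection{Local exactness}

\begin{prop}\label{prop:local}
Let $v\in\cS$ be a place of $E$. Then $(*)$ is exact for $H=G_{E_v}$.
\end{prop}

\begin{proof}
Suppose first that $v$ is finite. Only $i=2$ needs to be considered, and we show that the first map is surjective. Let $w$ be the place of $L$ singled out by the choice of decomposition group. Some element of $L_w^\times$ is not a $p$-th power in $L_w(\mu_{2p})$. Indeed, for odd $p$ a uniformizer will do. For $p=2$, the group $L_w^\times/L_w^{\times2}$ has order at least $4$, and at most two of its elements become trivial over $L_w(\mu_4)$. By Proposition \ref{prop:hasse}(2) and (4) applied to $L$, we can take such an element $a$ in $U$. Hence there is $g\in H$ that fixes $L'$ and has $\kappa_a(g)\not\equiv0\pmod p$.

Let $\Sigma$ contain $a$. For finite $\F_p[H]$-modules $A$, local duality identifies $H^2(H,A)$ naturally with the coinvariants $A(-1)_H$. By Lemma \ref{lem:action}(2), the map
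\[
H^2(H,\Gamma_\Sigma^j(m))\to H^2(H,B_\Sigma^{j+1}(m+j))
\]
is therefore zero. So $d$ maps onto $H^2(H,\Gamma^j_\Sigma(m))$, and we pass to the union over $\Sigma$.

If $v$ is archimedean, we may assume that $v$ is real and $p=2$. Cup product with $(-1)$ is then a bijection $H^k(H,A)\to H^{k+1}(H,A(1))$ for every $k\geq1$ and every $\F_2[H]$-module $A$. Let $z$ be a cycle in the middle term of $(*)$ and write $z=(-1)\cup y$. From $0=dz=(-1)\cup dy$ we get $dy=0$. Since $-1\in U$, formula \eqref{eq:dx} gives $z=d(x_{-1}\cup y)$.
\end{proof}

\subsection{Global exactness}

\begin{prop}\label{prop:global}
The complex $(*)$ is exact for $H=G_{E,\cS}$.
\end{prop}

\begin{proof}
By Recollection \ref{rec:PT}, restriction to the real places is bijective in degrees at least $3$ and surjective in degree $2$. So the case $i\geq3$ follows from Proposition \ref{prop:local}.

Let $z\in H^2(H,\Gamma^j(m))$ be a cycle. We first make it locally trivial at all the bad places. Finitely many $z_v$ are nonzero, and for each of them Proposition \ref{prop:local} gives $y_v$ with $z_v=dy_v$. Choose $\Sigma$ such that $z$ and these $y_v$ have coefficients in the direct summands $\Gamma_\Sigma^\bullet$ of $\Gamma^\bullet$. Put $N=L'(\Sigma^{1/p})$. This is an elementary extension of every field between $K$ and $L$. Let $S\subset\cS$ be a finite set containing the places with $z_v\neq0$, the archimedean places, those above $p$ and those ramified in $N$. Put $y_v=0$ at the places of $S$ where $z_v=0$. By Proposition \ref{prop:hasse}(2), the family $(y_v)_{v\in S}$ comes from a class $y\in H^1(H,\Gamma_\Sigma^{j+1}(m-1))$. Replacing $z$ by $z-dy$, we may assume that $z\in H^2(H,\Gamma^j_\Sigma(m))$ is locally trivial on $S$.

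Choose a representative $J$ in each $H$-orbit of $\Sigma^{(j)}$, and let $E_J\subset L$ be the fixed field of its stabilizer. By Shapiro's lemma,
\[
z=\sum_J\cores_{E_J/E}\big(u_J\cup x^{[J]}\big),
\]
where $u_J\in H^2(G_{E_J,\cS},\F_p(m))$ is the coefficient of $x^{[J]}$ in the restriction of $z$ to $E_J$. In particular $u_J$ is locally trivial above $S$. Since $d$ commutes with corestriction, it suffices to show that each $u_J\cup x^{[J]}$ is a boundary over $E_J$.

Apply Proposition \ref{prop:symbol} to $E_J$, $N$ and $S$ to write $u_J=e\cup(a)$. By Lemma \ref{lem:action}(1), the class $dx^{[J]}$ is inflated from $\Gal(N/E_J)$. We claim that
\[
e\cup dx^{[J]}=0\quad\text{in }H^2(G_{E_J,\cS},\Gamma_\Sigma^{j-1}(m)).
\]
By Proposition \ref{prop:hasse}(3), this can be checked locally. Above $S$ the first factor vanishes. At the places that split completely in $N$ the second factor vanishes. At all other places both factors are unramified. This proves the claim.

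We have $a\in U$, and $de=0$ because $e$ has coefficients in a twist of $\Gamma^0$. The Leibniz rule and \eqref{eq:dx} now give
\[
d\big(e\cup x^{[J]}\cup x_a\big)=-e\cup dx^{[J]}\cup x_a+e\cup x^{[J]}\cup(a)=u_J\cup x^{[J]}.\qedhere
\]
\end{proof}

\subsection{Passage to lattices}

\begin{notation}
Let $T$ be an Artin--Tate lattice unramified outside $\cS$. Put $W=T\otimes_{\Z_p}\Log$, with the filtration
\[
W_{\geq m}\coloneqq\sum_nT_{\geq n}\otimes\Log^{\leq n-m}.
\]
We have $W_{\geq m}=0$ for large $m$, and
\begin{equation}\label{eq:grW}
\gr^mW=\bigoplus_{n\geq m}\Z_p[\Omega_n\times U^{(n-m)}](m).
\end{equation}
Thus $\gr^mW$ is a direct sum of modules induced from $\Z_p(m)$ over the finitely many fields $E$ between $K$ and $L$. Replacing $\Log$ by $\Log_\Sigma$ defines Artin--Tate lattices $W_{\Sigma,\geq m}$, whose union is $W_{\geq m}$. A bar denotes reduction modulo $p$. We write $\delta$ for the boundary maps of
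\[
0\to W_{\geq m}\to W_{\geq m-1}\to\gr^{m-1}W\to0
\]
and of its reduction modulo $p$.
\end{notation}

\begin{prop}\label{prop:modp}
For $i\geq2$ and $m\in\Z$, the map $\delta\colon\HS^{i-1}(K,\gr^{m-1}\overline W)\to\HS^i(K,\overline W_{\geq m})$ is surjective.
\end{prop}

\begin{proof}
The boundary maps between consecutive graded pieces form a complex
\begin{equation}\label{eq:E1}
\HS^{i-1}(K,\gr^{m-1}\overline W)\to\HS^i(K,\gr^m\overline W)\to\HS^{i+1}(K,\gr^{m+1}\overline W).
\end{equation}
By \eqref{eq:grW}, the graded pieces of $T_{\geq n}\otimes\Log$ are direct summands of those of $W$. They therefore define a finite filtration of \eqref{eq:E1} by subcomplexes. Its quotients are the complexes \eqref{eq:E1} attached to the lattices $\gr^nT$. By Shapiro's lemma, these are direct sums of complexes $(*)$ with $H=G_{E,\cS}$ and $j=n-m$, or have zero middle term if $n<m$. Hence \eqref{eq:E1} is exact by Proposition \ref{prop:global}.

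We now use descending induction on $m$. There is nothing to prove for large $m$. Let $c\in\HS^i(K,\overline W_{\geq m})$. Its image in the middle term of \eqref{eq:E1} is a cycle, hence the image of some $y$. Then $c-\delta y$ comes from $\HS^i(K,\overline W_{\geq m+1})$. The statement for $m+1$ says that this group maps to zero in $\HS^i(K,\overline W_{\geq m})$. So $c=\delta y$.
\end{proof}

\begin{thm}\label{thm:lattices}
For $i\geq2$, the map $\HS^i(K,W_{\geq i})\to\HS^i(K,W_{\geq i-1})$ is zero.
\end{thm}

\begin{proof}
We must show that the cokernel $C$ of
\[
\delta\colon\HS^{i-1}(K,\gr^{i-1}W)\to\HS^i(K,W_{\geq i})
\]
vanishes. The module $W_{\geq i}$ has finitely many nonzero graded pieces, all of twist at least $2$. By \eqref{eq:grW} and Proposition \ref{prop:exponent}, $C$ is killed by a power of $p$.

Let $c\in\HS^i(K,W_{\geq i})$. By Proposition \ref{prop:modp}, its reduction modulo $p$ has the form $\delta\bar y$. By \eqref{eq:grW} and Lemma \ref{lem:H90}, the class $\bar y$ lifts to some $y\in\HS^{i-1}(K,\gr^{i-1}W)$. Then $c-\delta y$ reduces to zero, so it is divisible by $p$. Thus $C=pC$, and $C=0$.
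\end{proof}

\begin{cor}\label{cor:lattices}
Let $i\geq2$. Let $T$ be an Artin--Tate lattice with twists at least $i$, unramified outside a finite set $S$, and let $c\in H^i(G_{K,S},T)$. There are a finite $G_K$-stable subset $\Sigma\subset L^\times$, an integer $j$ and a finite set $S'\supset S$ such that $c$ maps to zero in
\[
H^i\big(G_{K,S'},(T\otimes\Log_\Sigma^{\leq j})_{\geq i-1}\big).
\]
\end{cor}

\begin{proof}
Choose an admissible set $\cS$ containing $S$. The map $t\mapsto t\otimes1$ sends $T$ into $W_{\geq i}$. By Theorem \ref{thm:lattices}, $c$ vanishes in $H^i(G_{K,S'},W_{\Sigma,\geq i-1})$ for some $\Sigma$ and $S'$. For large $j$ we have $W_{\Sigma,\geq i-1}=(T\otimes\Log_\Sigma^{\leq j})_{\geq i-1}$.
\end{proof}

\section{The $K(\pi,1)$ property}\label{sec:proof}

Let $M/K$ be any Galois extension. In this section, logarithmic motives are the $\LL(p,\Sigma,j)$ with $\Sigma\subset M^\times$. They belong to $\MAT(M/K,\Z)$, and there are countably many of them.

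\subsection{Integral coefficients}

\begin{thm}\label{thm:efface}
Let $Y\in\MAT(M/K,\Z)$, let $i\geq2$ and let $c\in\HM^i(Y)$. There are logarithmic motives $\LL_1,\dots,\LL_s$ such that the product of their units sends $c$ to zero in $\HM^i(Y\otimes\LL_1\otimes\dots\otimes\LL_s)$.
\end{thm}

\begin{proof}
The motive $Y$ belongs to $\MAT(L/K,\Z)$ for some finite Galois subextension $L$ of $M/K$. By Recollection \ref{rec:motivic}(1), the map $\HM^i(Y_{\geq i})\to\HM^i(Y)$ is surjective. So we may assume that the twists of $Y$ are at least $i$. The class $c$ is torsion by Lemma \ref{lem:basic}. It suffices to kill each of its primary components with one logarithmic motive, so we assume that $c$ is $p$-primary.

Write $c=\beta(x)$ with $x\in\HM^{i-1}(Y\otimes\Q_p/\Z_p)$, and put $T=T_pY$. The module $T\otimes\Q_p/\Z_p$ is discrete and finitely ramified. Hence $\rho(x)$ is inflated from a class $x_S$ of $G_{K,S}$ for some finite $S$. Apply Corollary \ref{cor:lattices} to $\beta(x_S)$ to obtain $\Sigma$, $j$ and $S'$. Put
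\[
\LL=\LL(p,\Sigma,j)\qquad\text{and}\qquad Y'=(Y\otimes\LL)_{\geq i-1}.
\]
The map $Y\to Y\otimes\LL$ factors through $Y'$. By Proposition \ref{prop:lift}, the realization of $Y\to Y'$ is the map $T\to(T\otimes\Log_\Sigma^{\leq j})_{\geq i-1}$. Therefore the image of $x$ in $\HM^{i-1}(Y'\otimes\Q_p/\Z_p)$ satisfies the assumption of Proposition \ref{prop:back} for the set $S'$. It follows that $c$ vanishes in $\HM^i(Y')$, hence in $\HM^i(Y\otimes\LL)$.
\end{proof}

\subsection{Change of coefficients}

\begin{construction}
Choose a sequence $\LL_1,\LL_2,\dots$ in which every logarithmic motive occurs infinitely often, and put $A_s=\LL_1\otimes\dots\otimes\LL_s$. The units give admissible monomorphisms $\Z\to A_1\to A_2\to\cdots$ in $\MAT(M/K,\Z)$. For $Y\in\DM(K,\Lambda)$ define
\[
H^i_\infty(Y)\coloneqq\varinjlim_s\HM^i(Y\otimes A_s).
\]
This is a cohomological functor of $Y$.
\end{construction}

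\begin{prop}\label{prop:acyclic}
For every commutative ring $\Lambda$, every $Y\in\MAT(M/K,\Lambda)$ and every $i\geq2$, we have $H^i_\infty(Y)=0$.
\end{prop}

\begin{proof}
For $\Lambda=\Z$, apply Theorem \ref{thm:efface} to the motives $Y\otimes A_s$. The logarithmic motives that it provides occur at distinct places in the sequence after the index $s$. For general $\Lambda$, the colimit of the sequences \eqref{eq:UCT} gives the result for the generators $\Lambda[E](n)=\Z[E](n)\otimes\Lambda$. The vanishing is preserved by extensions.
\end{proof}

\begin{thm}\label{thm:main}
Let $K$ be a number field, let $M/K$ be a Galois extension and let $\Lambda$ be a commutative ring. Put $\cM=\MAT(M/K,\Lambda)$. Then Conjecture \ref{conj} holds for $\cM$, all the maps $\theta^i$ are bijective, and $D^b(\cM)$ is equivalent to the triangulated subcategory of $\DM(K,\Lambda)$ generated by $\cM$.
\end{thm}

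\begin{proof}
A morphism $X\to Y[i]$ with $X,Y\in\cM$ is an element of $\HM^i(X^\vee\otimes Y)$. If $i\geq2$, Proposition \ref{prop:acyclic} shows that it is killed by $Y\to Y\otimes A_s$ for some $s$. The cone $Y\otimes(A_s/\Z)$ of this map lies in $\cM$, so the map is an admissible monomorphism. Now apply Lemma \ref{lem:criterion}.
\end{proof}

\section{Rings of $S$-integers}\label{sec:integers}

\subsection{Auxiliary primes are necessary}

With rational coefficients, the $\Ext$ groups of mixed Tate motives unramified outside a finite set of primes are the expected $K$-groups of the ring of $S$-integers \cite{DG}. We show that this fails integrally.

Let $\ell$ be a prime. We say that $Y\in\MAT(\Q/\Q,\Z)$ is \emph{unramified outside $\ell$} if $T_qY$ is unramified outside $\{\ell,q,\infty\}$ for every prime $q$. For an odd prime $p\neq\ell$ put $S=\{\ell,p,\infty\}$. The group $H^2(G_{\Q,S},\Z_p(3))$ is $K_4(\Z[1/\ell])\otimes\Z_p$; see \cite[Chapter VI]{We}. The analogue of Theorem \ref{thm:main} over $\Z[1/\ell]$ would imply that each of its elements is a product of two extensions unramified outside $\ell$.

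\begin{prop}\label{prop:counter}
Let $p\geq5$ be a prime dividing $\ell+1$, for instance $\ell=13$ and $p=7$.
\begin{enumerate}
\item The group $H^2(G_{\Q,S},\Z_p(3))$ is nonzero.
\item Let $Y\to X\to\Z$ and $\Z(3)\to X'\to Y$ be exact sequences of mixed Tate motives unramified outside $\ell$. The product of their realizations in $H^2(G_{\Q,S},\Z_p(3))$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
By Recollection \ref{rec:PT}, the group in (1) surjects onto $H^2(G_{\Q,S},\F_p(3))$, which surjects onto $H^2(\Q_\ell,\F_p(3))$. The latter is dual to $H^0(\Q_\ell,\F_p(-2))$. It is nonzero because $\ell^2\equiv1\pmod p$.

For (2), Recollection \ref{rec:twists} shows that the first extension class lifts to $Y_{\geq1}$, and that the restriction of the second one to $Y_{\geq1}$ descends to $Y_{\geq1}/Y_{\geq3}$. We may therefore assume that the twists of $Y$ lie in $\{1,2\}$. The realizations of the new middle terms are subquotients of the old ones, so they are still unramified outside $\ell$.

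Let $T$ be $T_pX$ or $T_pX'$. Its twists lie among three consecutive integers. We claim that the Galois action on $T$ factors through
\[
\Pi=\Gal\big(\Q(\mu_{p^\infty},\ell^{1/p^\infty})/\Q\big)\simeq\Z_p(1)\rtimes\Z_p^\times .
\]
The extensions between consecutive graded pieces of the motive are matrices with entries in $\Q^\times$. By the ramification condition, these entries lie in $\pm\ell^{\Z}$. As $p$ is odd, in a suitable basis of $T$ an element $g\in G_{\Q,S}$ acts by
\[
\big(1+\kappa_\ell(g)\nu+c(g)\big)D(g).
\]
Here $D(g)$ is multiplication by $\chi(g)^n$ in twist $n$, the constant matrix $\nu$ raises the twist by one, and $c(g)$ raises it by two. The formula $g\mapsto\exp(\kappa_\ell(g)\nu)D(g)$ also defines a representation, and it factors through $\Pi$. The difference $c-\kappa_\ell^2\nu^2/2$ is then a cocycle with values in a sum of copies of $\Z_p(2)$. Now $H^1(G_{\Q,S},\Z_p(2))=0$: its rank is that of $K_3(\Q)$, which is zero, and its torsion subgroup is $H^0(G_\Q,\Q_p/\Z_p(2))$, which is zero for $p\geq5$. So the two representations are conjugate, and the claim follows.

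The product in (2) is thus inflated from $H^2(\Pi,\Z_p(3))$. By the Hochschild--Serre spectral sequence, this group is $H^1(\Z_p^\times,\Z_p(2))$. It vanishes because the subgroup $\mu_{p-1}\subset\Z_p^\times$ acts on $\Z_p(2)$ through a nontrivial character.
\end{proof}

\end{document}
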